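\documentclass[11pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[]{Optimal metrics for Laplace eigenvalues via a square hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Petrides' theorem that the first Laplace eigenvalue, and a large class of functions of finitely many eigenvalues, admit optimal metrics on closed orientable surfaces of every genus. As in the earlier proofs, a known compactness criterion reduces the theorem to a strict inequality between consecutive genera. We obtain this inequality from an explicit test metric: remove a small square, glue its opposite sides, and correct the conformal factor. Starting from any metric, this strictly increases any prescribed finite number of renormalized eigenvalues at once. The verification uses only linear estimates, and it applies without change to cross-caps.
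\end{abstract}

\maketitle

How large can the Laplace eigenvalues of a closed surface of given area and topology be? Hersch \cite{hersch} showed that the first eigenvalue of a sphere is largest for the round metric, and Yang and Yau \cite{yangyau} bounded it in terms of the genus. Nadirashvili \cite{nadirashvili} solved the problem on the torus and found that maximal metrics are induced by minimal immersions into spheres. Genus two was settled by Nayatani and Shoda \cite{nayatanishoda}.

The existence of a maximal metric in every genus was proved by Petrides \cite{petrides24}, who also treated combinations of eigenvalues. Karpukhin, Petrides and Stern \cite{kps} then gave a shorter argument for the first eigenvalue, which includes non-orientable surfaces. Both proofs argue by contradiction and rely on a nonlinear variational problem on the surface with one more handle. In this paper we replace that step by a direct construction.

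\subsection*{Main existence results}

All surfaces are closed and connected, and $\Sigma_\gamma$ is the orientable surface of genus $\gamma$. We write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of $\Delta_g=-\mathrm{div}_g\nabla$ and $A_g(\Sigma)$ for the area, and we set
$$ \bar\lambda_k(\Sigma,g):=\lambda_k(\Sigma,g)A_g(\Sigma),\qquad \Lambda_k(\Sigma):=\sup_g\bar\lambda_k(\Sigma,g). $$
Suprema and infima are taken over smooth metrics. The three theorems below are the main results of \cite{petrides24}.

\begin{theo}\label{theo:first}
For every $\gamma\geq0$, the supremum $\Lambda_1(\Sigma_\gamma)$ is attained by a metric which is smooth away from finitely many conical singularities.
\end{theo}

\begin{theo}\label{theo:gap}
For every $\gamma\geq1$, we have $\Lambda_1(\Sigma_\gamma)>\Lambda_1(\Sigma_{\gamma-1})$.
\end{theo}

Let $F:[0,\infty)^m\to\R\cup\{+\infty\}$ be continuous. Assume that $F$ is finite and $\mathcal C^1$ on $(0,\infty)^m$, with partial derivatives that extend continuously to the boundary, infinite values being allowed there. Assume also that
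$$ (H)\qquad \text{for each $i$, either $\partial_iF<0$ on $(0,\infty)^m$ or $\partial_iF=0$ on $(0,\infty)^m$.} $$
We set
$$ E(\Sigma,g):=F(\bar\lambda_1,\bar\lambda_2,\dots,\bar\lambda_m),\qquad E_0(\Sigma,g):=F(0,\bar\lambda_2,\dots,\bar\lambda_m), $$
where $\bar\lambda_k=\bar\lambda_k(\Sigma,g)$, and
$$ I(\gamma):=\inf_gE(\Sigma_\gamma,g),\qquad I_0(\gamma):=\inf_gE_0(\Sigma_\gamma,g). $$

\begin{theo}\label{theo:general}
If $I(\gamma)<I_0(\gamma)$, then $I(\gamma)$ is attained by a metric which is smooth away from finitely many conical singularities. If in addition $\gamma\geq1$, then $I(\gamma)<I(\gamma-1)$.
\end{theo}

We derive them from a statement in which neither $F$ nor optimality appears. By a \emph{bounded metric} we mean $g=fg_0$, where $g_0$ is a smooth metric and $f\in L^\infty$ is positive almost everywhere. A point is \emph{regular} if $f$ is smooth and positive near it.

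\begin{theo}\label{theo:surgery}
Let $g$ be a bounded metric on $\Sigma$ with a regular point, and let $m\geq1$. Let $\tilde\Sigma$ be either $\Sigma\sharp\mathbb T^2$ or $\Sigma\sharp\mathbb{RP}^2$. Then $\tilde\Sigma$ carries a smooth metric $\tilde g$ such that
$$ \bar\lambda_k(\tilde\Sigma,\tilde g)>\bar\lambda_k(\Sigma,g)\qquad\text{for all }1\leq k\leq m. $$
\end{theo}

\subsection*{Overview of earlier approaches}

The starting point is the following published criterion. It was proved in \cite{petrides14} for the first eigenvalue and in \cite{petrides23} for combinations. We state it in the form in which it is recalled and applied in \cite{petrides24}.

\begin{theo}[Petrides \cite{petrides14,petrides23}]\label{theo:criterion}
Assume that $I(\gamma)<I_0(\gamma)$ and that $I(\gamma)<I(\gamma')$ for all $0\leq\gamma'<\gamma$. Then $I(\gamma)=E(\Sigma_\gamma,fg_0)$ for a smooth metric $g_0$ and a smooth function $f\geq0$ which vanishes only at finitely many conical singularities.
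\end{theo}

We use this criterion as a black box, as \cite{petrides24} and \cite{kps} do. Apart from it, we need only textbook facts on Sobolev spaces and linear elliptic equations. What stayed open for ten years after \cite{petrides14} was the strict inequality between genera in its hypothesis.

For a single eigenvalue, the non-strict inequality goes back to Colbois and El Soufi \cite{ces}. Matthiesen and Siffert \cite{ms-asym,ms-handle} sought the strict one by attaching thin handles and expanding the first eigenvalue. As reported in \cite{petrides24,kps}, that approach was not completed. Karpukhin, Kusner, McGrath and Stern \cite{kkms} showed that if the strict inequality fails, then any two points are identified by some sphere-valued map by first eigenfunctions. The two complete proofs build on this idea.
\begin{itemize}
\item In \cite{petrides24}, Ekeland's principle on a space of metrics and bilinear forms produces almost harmonic, almost conformal maps on the surface with a handle. A contradiction appears after three limits, in the width of the handle, its modulus, and the distance between its feet.
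\item In \cite{kps}, the min-max theory of harmonic maps of \cite{ks} supplies sphere-valued maps of controlled energy. A cross-cap or a twisted handle is attached near a point $p$. Extension operators adapted to its symmetry, followed by a bootstrap, give an eigenmap whose differential vanishes at $p$, which is impossible. The min-max input is not available for general combinations, so this argument does not give Theorem \ref{theo:general}.
\end{itemize}

Our proof of Theorem \ref{theo:surgery} uses none of these tools. We remove a square $Q$ of side $\eps$ centered at $p$ and glue its opposite sides. If a function on the new surface is extended across $Q$ to a function $u$ on $\Sigma$, the divergence theorem gives
$$ \int_Q\nabla u\,dx=0. $$
The gradient of an eigenfunction $\varphi$ of $\Sigma$ is nearly constant on $Q$, so it is nearly orthogonal to $\nabla u$ there. By Pythagoras' theorem, a function close to $\varphi$ then pays an extra energy $\eps^2|\nabla\varphi(p)|^2$ for respecting the gluing. This gain vanishes for some eigenfunctions. However, an explicit conformal factor converts it into a gain of area, which benefits all the renormalized eigenvalues equally.

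The closest earlier work is \cite{kps}, and two ideas come from there. The first is that a gluing with antipodal symmetry near one point detects the gradients of eigenfunctions. The second is that, for $\bar\lambda_1$, the initial metric need not be optimal. Our choice of conformal factor is an explicit dual form of the final contradiction in \cite{petrides24,kps}, in the spirit of the duality argument of \cite{nadirashvili}. Harmonic extension across small holes is classical \cite{rauchtaylor}. Splitting a function into an eigenfunction and a remainder controlled by the spectral gap is also done in \cite{kkms,petrides24,kps}. Pairing the sides of a polygonal hole is a familiar operation on flat surfaces. What seems to be new is its use here, through the orthogonality above, and Theorem \ref{theo:surgery} for $m\geq2$.

\subsection*{Side results}

Matthiesen and Siffert \cite{ms} extended the criterion for $\bar\lambda_1$ to non-orientable surfaces: $\Lambda_1(\tilde\Sigma)$ is attained, with the regularity of Theorem \ref{theo:criterion}, if $\Lambda_1(\tilde\Sigma)>\Lambda_1(\Sigma)$ whenever $\tilde\Sigma$ is $\Sigma\sharp\mathbb T^2$ or $\Sigma\sharp\mathbb{RP}^2$. By induction on the Euler characteristic, starting from the round sphere, Theorem \ref{theo:surgery} therefore recovers the theorem of \cite{kps} that $\Lambda_1$ is attained on every closed surface. It also gives $\Lambda_k(\Sigma\sharp\mathbb{RP}^2)>\Lambda_k(\Sigma)$, an inequality expected in \cite{kps}, whenever $\Lambda_k(\Sigma)$ is attained by such a metric. We do not address the Steklov conjecture stated in \cite{petrides24}.

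\subsection*{Organization of the paper}

Section \ref{sec:framework} collects standard facts on bounded metrics. In Section \ref{sec:square} we construct the test metric, bound its eigenvalues from below, and deduce the theorems.

\section{Variational framework}\label{sec:framework}

\subsection{Eigenvalues of bounded metrics}

Let $g=fg_0$ be a bounded metric on $\Sigma$. For $U\subset\Sigma$ we set
$$ D_U(v):=\int_U|\nabla v|_g^2\,dA_g,\qquad \|v\|_g^2:=\int_\Sigma v^2\,dA_g. $$
The energy $D_U$ depends only on the conformal class. The norms $\|\cdot\|_{L^q}$ and the Sobolev spaces refer to $g_0$. The eigenvalues are
\begin{equation}\label{eq:minmax}
\lambda_k(\Sigma,g)=\inf_V\max_{v\in V\setminus\{0\}}\frac{D_\Sigma(v)}{\|v\|_g^2},
\end{equation}
where $V$ runs over the subspaces of $\mathcal C^\infty(\Sigma)$ of dimension $k+1$.

If $\bar v$ is the $g_0$-mean of $v\in H^1(\Sigma)$, then $\|v-\bar v\|_{L^4}^2\leq CD_\Sigma(v)$ by the Sobolev--Poincar\'e inequality, and $\|\bar v\|_g\leq\|v\|_g+C\|v-\bar v\|_{L^4}$. Hence
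\begin{equation}\label{eq:sobolev}
\|v\|_{L^4}^2\leq C\left(D_\Sigma(v)+\|v\|_g^2\right).
\end{equation}
In particular, $D_\Sigma+\|\cdot\|_g^2$ is equivalent to the square of the $H^1$ norm. Since $H^1(\Sigma)$ embeds compactly in $L^2(dA_g)$, the latter space has an orthonormal basis $(\varphi_j)_{j\geq0}$ with $\Delta_{g_0}\varphi_j=\lambda_jf\varphi_j$. By elliptic regularity, the $\varphi_j$ are continuous on $\Sigma$ and smooth near regular points.

\subsection{Regularization of bounded metrics}

\begin{lem}\label{lem:smooth}
For every bounded metric $g$, there are smooth metrics $g_n$ such that $\liminf_{n}\bar\lambda_k(\Sigma,g_n)\geq\bar\lambda_k(\Sigma,g)$ for all $k\geq1$.
\end{lem}

\begin{proof}
Take $g_n=f_ng_0$, where the $f_n$ are smooth, positive and converge to $f$ in $L^2$. The areas converge. By the Cauchy--Schwarz inequality and \eqref{eq:sobolev},
$$ \|v\|_{g_n}^2\leq(1+\delta_n)\|v\|_g^2+\delta_nD_\Sigma(v),\qquad \delta_n:=C\|f_n-f\|_{L^2}\to0. $$
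Then \eqref{eq:minmax} gives $\lambda_k(\Sigma,g_n)^{-1}\leq(1+\delta_n)\lambda_k(\Sigma,g)^{-1}+\delta_n$.
\end{proof}

\section{Laplace eigenvalues in the handle and cross-cap cases}\label{sec:square}

We fix $\Sigma$, $g$ and $m$ as in Theorem \ref{theo:surgery}, together with a regular point $p$, and write $\lambda_k=\lambda_k(\Sigma,g)$. Constants, including those in $O(\cdot)$ and the threshold for $\eps$ to be small, depend only on these data and on the chart chosen below.

\subsection{Choice of the surface}

Take isothermal coordinates $x=(x_1,x_2)$ centered at $p$ in which $g=\rho(x)|dx|^2$ with $\rho(0)=1$. For small $\eps>0$, set
$$ Q:=\left(-\tfrac\eps2,\tfrac\eps2\right)^2,\qquad \Omega:=\Sigma\setminus Q. $$
Let $\tilde\Sigma_\eps$ be the quotient of $\Omega$ in which each side of $Q$ is glued to the opposite side,
\begin{itemize}
\item by the translations $x\mapsto x\pm(\eps,0)$ and $x\mapsto x\pm(0,\eps)$ in the handle case;
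\item by the map $x\mapsto-x$ in the cross-cap case.
\end{itemize}
These pairings turn the closed square into $\mathbb T^2$ and $\mathbb{RP}^2$ respectively. So they turn a collar of $\partial Q$, whether inner or outer, into $\mathbb T^2$ or $\mathbb{RP}^2$ minus a disk. Thus $\tilde\Sigma_\eps$ is $\Sigma\sharp\mathbb T^2$ in the first case and $\Sigma\sharp\mathbb{RP}^2$ in the second.

The sides are glued by Euclidean isometries, so $|dx|^2$ descends to a flat metric near the seams, with cone points at the images of the corners. There is one cone point of angle $\alpha=6\pi$ in the handle case, and there are two of angle $\alpha=3\pi$ in the cross-cap case. If $(r,\theta)$ are polar coordinates at such a point, then $z=r^{2\pi/\alpha}e^{2\pi i\theta/\alpha}$ is a chart in which the flat metric is a constant multiple of $|z|^{\alpha/\pi-2}|dz|^2$. This gives $\tilde\Sigma_\eps$ a smooth structure and a smooth conformal class. Since $\alpha\geq2\pi$, the metric $g|_\Omega$ descends to a bounded metric in this class.

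\subsection{Choice of the conformal factor}

Set $\kappa:=\lambda_1/\lambda_m>0$.

\begin{cl}\label{cl:h}
There is a continuous function $h$ on $\Sigma$ with $\int_\Sigma h\,dA_g=1+\kappa$ such that every eigenfunction $\varphi$ with eigenvalue $\lambda\in[\lambda_1,\lambda_m]$ satisfies
\begin{equation}\label{eq:h}
\int_\Sigma h\varphi^2\,dA_g\leq\varphi(p)^2+\frac{|\nabla\varphi(p)|^2}{\lambda}.
\end{equation}
\end{cl}

\begin{proof}
The constants and the squares of these eigenfunctions span a finite-dimensional space $W$. Let $h\in W$ represent, for the scalar product of $L^2(dA_g)$, the linear form on $W$
$$ T(\xi):=(1+\kappa)\,\xi(p)-\frac1{2\lambda_m}\Delta_g\xi(p). $$
We have $T(1)=1+\kappa$. Since $\frac12\Delta_g(\varphi^2)=\lambda\varphi^2-|\nabla\varphi|_g^2$ near $p$, we also have
$$ T(\varphi^2)=\left(1-\frac{\lambda-\lambda_1}{\lambda_m}\right)\varphi(p)^2+\frac{|\nabla\varphi(p)|^2}{\lambda_m}, $$
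which gives \eqref{eq:h}.
\end{proof}

Our test metric on $\tilde\Sigma_\eps$ is the bounded metric
$$ g_\eps:=(1+\eps^2h)\,g|_\Omega. $$
As $Q$ has area $\eps^2+O(\eps^3)$ for $g$, we have
\begin{equation}\label{eq:area}
A_{g_\eps}(\tilde\Sigma_\eps)=A_g(\Sigma)+\kappa\eps^2+O(\eps^3).
\end{equation}
It remains to show that the eigenvalues drop by at most $o(\eps^2)$.

\subsection{Extension of test functions to $\Sigma$}

A function $v\in\mathcal C^\infty(\tilde\Sigma_\eps)$ lifts to a continuous function on $\Omega$ with the same finite energy. We extend this lift harmonically to $Q$ and call the result $u\in H^1(\Sigma)$ the \emph{extension} of $v$. The map $v\mapsto u$ is linear and injective. We write $2Q:=(-\eps,\eps)^2$.

\begin{cl}\label{cl:extension}
Every extension $u$ satisfies
$$ \int_Q\nabla u\,dx=0\qquad\text{and}\qquad D_Q(u)\leq C\,D_{2Q\setminus Q}(u). $$
\end{cl}

\begin{proof}
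We have $\int_Q\nabla u\,dx=\int_{\partial Q}u\,\nu\,ds$, where $\nu$ is the outer Euclidean unit normal. The gluing preserves $u$ and $ds$ and reverses $\nu$, so the contributions of opposite sides cancel.

The inequality is invariant under dilations of the plane and under adding a constant to $u$. We may thus assume that $Q$ is the unit square and that $u$ has mean zero on $2Q\setminus Q$. The trace theorem and the Poincar\'e inequality on $2Q\setminus Q$ then give $D_Q(u)\leq C\|u\|_{H^{1/2}(\partial Q)}^2\leq C'D_{2Q\setminus Q}(u)$.
\end{proof}

No other property of the gluing enters the estimates below.

\subsection{Estimates on the eigenvalues}

\begin{prop}\label{prop:main}
For $1\leq k\leq m$ and small $\eps$,
$$ \lambda_k(\tilde\Sigma_\eps,g_\eps)\geq\lambda_k-C\eps^{5/2}. $$
\end{prop}

\begin{proof}
Write $\lambda=\lambda_k$, and let $\mu$ be the smallest eigenvalue of $(\Sigma,g)$ strictly above $\lambda$. Any subspace of $\mathcal C^\infty(\tilde\Sigma_\eps)$ of dimension $k+1$ contains a function whose extension $u$ satisfies $\|u\|_g=1$ and is orthogonal to $\varphi_0,\dots,\varphi_{k-1}$ in $L^2(dA_g)$. By \eqref{eq:minmax}, it suffices to prove that every such $u$ satisfies
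\begin{equation}\label{eq:goal}
D_\Omega(u)\geq(\lambda-C\eps^{5/2})M,\qquad\text{where } M:=\int_\Omega(1+\eps^2h)u^2\,dA_g.
\end{equation}

Write $u=\varphi+w$, where $\varphi$ is the projection of $u$ on the eigenspace of $\lambda$. Only eigenvalues at least $\mu$ occur in the expansion $w=\sum_j w_j\varphi_j$. Since $\|\varphi\|_g\leq1$ and the eigenspace is finite-dimensional, $\varphi$ is uniformly bounded on $\Sigma$, and so are its first two derivatives near $p$. We measure all errors by
$$ t:=\left(D_\Omega(w)+\eps^2\right)^{1/2}\geq\eps. $$

\medskip

\noindent\textbf{Step 1:} We control the remainder $w$ by its energy outside the square:
\begin{gather}
D_Q(u)+D_Q(w)+\|w\|_{L^4}^2\leq Ct^2,\label{eq:rest}\\
\mu\|w\|_g^2\leq D_\Omega(w)+C\eps^{1/2}t^2.\label{eq:spectralgap}
\end{gather}

\noindent\textbf{Proof of Step 1:} Since $D_{2Q}(\varphi)\leq C\eps^2$, Claim \ref{cl:extension} gives $D_Q(u)\leq Ct^2$, and hence $D_Q(w)\leq Ct^2$. Then $\mu\|w\|_g^2\leq D_\Sigma(w)\leq Ct^2$, and \eqref{eq:sobolev} completes the proof of \eqref{eq:rest}.

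Let $\psi:=\sum_j\lambda_j^{-1}w_j\varphi_j$, so that $\Delta_{g_0}\psi=fw$ and $D_\Sigma(\psi)\leq\mu^{-1}\|w\|_g^2$. By H\"older's inequality, the embedding $H^2\subset W^{1,4}$ and the $H^2$ estimate on $(\Sigma,g_0)$,
$$ D_Q(\psi)\leq C\eps\|\nabla\psi\|_{L^4}^2\leq C\eps\|fw\|_{L^2}^2\leq C\eps\|w\|_g^2. $$
We test the equation of $\psi$ against $w$ and split the integral between $\Omega$ and $Q$:
$$ \|w\|_g^2=\int_\Sigma\langle\nabla w,\nabla\psi\rangle_g\,dA_g\leq\left(\mu^{-1/2}D_\Omega(w)^{1/2}+C\eps^{1/2}t\right)\|w\|_g. $$
Cancelling $\|w\|_g$ and squaring gives \eqref{eq:spectralgap}.

\medskip

\noindent\textbf{Step 2:} We compute the energy:
\begin{equation}\label{eq:energy}
D_\Omega(u)=\lambda+D_\Omega(w)-\lambda\|w\|_g^2+\eps^2|\nabla\varphi(p)|^2+O(\eps t^2).
\end{equation}

\noindent\textbf{Proof of Step 2:} By Claim \ref{cl:extension}, $\nabla u$ has mean zero on $Q$. Moreover $|\nabla\varphi-\nabla\varphi(p)|\leq C\eps$ there. With \eqref{eq:rest}, we get
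$$ \int_Q\nabla u\cdot\nabla\varphi\,dx=\int_Q\nabla u\cdot\left(\nabla\varphi-\nabla\varphi(p)\right)dx=O(\eps^2t). $$
Since $w=u-\varphi$ and $\eps\leq t$, it follows that
$$ D_Q(w)-D_Q(u)=D_Q(\varphi)+O(\eps^2t)=\eps^2|\nabla\varphi(p)|^2+O(\eps t^2). $$
On the whole of $\Sigma$, the functions $\varphi$ and $w$ are orthogonal both in $L^2(dA_g)$ and for the energy. Hence $D_\Sigma(u)=\lambda(1-\|w\|_g^2)+D_\Sigma(w)$, that is,
$$ D_\Omega(u)=\lambda+D_\Omega(w)-\lambda\|w\|_g^2+D_Q(w)-D_Q(u). $$
This proves \eqref{eq:energy}.

\medskip

\noindent\textbf{Step 3:} We compute the mass:
\begin{equation}\label{eq:mass}
M=1+\eps^2\left(\int_\Sigma h\varphi^2\,dA_g-\varphi(p)^2\right)+O(\eps^{1/2}t^2).
\end{equation}

\noindent\textbf{Proof of Step 3:} We have
$$ M=1+\eps^2\int_\Sigma hu^2\,dA_g-\int_Q(1+\eps^2h)u^2\,dA_g. $$
By H\"older's inequality and \eqref{eq:rest},
\begin{gather*}
\int_\Sigma|u^2-\varphi^2|\,dA_g\leq\|w\|_g\|u+\varphi\|_g\leq Ct,\\
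\int_Q|u^2-\varphi^2|\,dA_g\leq C\int_Q\left(|w|+w^2\right)dx\leq C\left(\eps^{3/2}t+\eps t^2\right).
\end{gather*}
As $\eps\leq t$, replacing $u$ by $\varphi$ in the two integrals in $M$ costs $O(\eps^{1/2}t^2)$. Finally, $\int_Q(1+\eps^2h)\varphi^2\,dA_g=\eps^2\varphi(p)^2+O(\eps^3)$, and \eqref{eq:mass} follows.

\medskip

\noindent\textbf{Step 4:} We prove \eqref{eq:goal}.

\medskip

\noindent\textbf{Proof of Step 4:} Subtract $\lambda$ times \eqref{eq:mass} from \eqref{eq:energy}. By \eqref{eq:h}, the terms involving $\varphi$ have a non-negative sum. Using \eqref{eq:spectralgap}, we are left with
$$ D_\Omega(u)-\lambda M\geq\left(1-\frac\lambda\mu\right)D_\Omega(w)-C\eps^{1/2}\left(D_\Omega(w)+\eps^2\right)\geq c\,D_\Omega(w)-C\eps^{5/2} $$
for small $\eps$, where $c:=\frac12(1-\lambda/\mu)>0$. If the right-hand side is non-negative, then \eqref{eq:goal} holds. Otherwise $t=O(\eps)$, so that $M\geq\frac12$ by \eqref{eq:mass}, and $D_\Omega(u)-\lambda M\geq-2C\eps^{5/2}M$.
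\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{theo:surgery}]
By \eqref{eq:area} and Proposition \ref{prop:main},
$$ \bar\lambda_k(\tilde\Sigma_\eps,g_\eps)\geq\bar\lambda_k(\Sigma,g)+\kappa\lambda_k\eps^2-C\eps^{5/2}\qquad\text{for }1\leq k\leq m. $$
Fix $\eps$ so small that $\kappa\lambda_1\eps^2>C\eps^{5/2}$, and apply Lemma \ref{lem:smooth} to $(\tilde\Sigma_\eps,g_\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:general}]
We follow the induction of \cite{petrides24}. By $(H)$ and continuity, $F$ is non-increasing in each variable on $[0,\infty)^m$. Theorem \ref{theo:surgery}, applied to smooth metrics, therefore shows that $I$ and $I_0$ are non-increasing in the genus.

For $\gamma=0$, the statement is Theorem \ref{theo:criterion}. Let $\gamma\geq1$ satisfy $I(\gamma)<I_0(\gamma)$, and assume the statement in genus $\gamma-1$. The function $F$ must depend on its first variable, so $\partial_1F<0$ on $(0,\infty)^m$ by $(H)$. Suppose that $I(\gamma)=I(\gamma-1)$. Then
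$$ I(\gamma-1)=I(\gamma)<I_0(\gamma)\leq I_0(\gamma-1). $$
By the induction hypothesis and the monotonicity of $I$, Theorem \ref{theo:criterion} applies in genus $\gamma-1$. So $I(\gamma-1)$ is attained by a bounded metric $g$ with a regular point. Theorem \ref{theo:surgery} then provides a smooth metric $\tilde g$ on $\Sigma_\gamma$ with
$$ I(\gamma)\leq E(\Sigma_\gamma,\tilde g)<E(\Sigma_{\gamma-1},g)=I(\gamma-1), $$
a contradiction. Hence $I(\gamma)<I(\gamma-1)\leq I(\gamma')$ for all $\gamma'<\gamma$, and Theorem \ref{theo:criterion} gives a minimizer in genus $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:first} and \ref{theo:gap}]
Take $m=1$ and $F(x)=1/x$ in Theorem \ref{theo:general}. For every $\gamma$, we have $I(\gamma)=1/\Lambda_1(\Sigma_\gamma)<+\infty=I_0(\gamma)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ces} B. Colbois, A. El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the ``conformal spectrum''}, Ann. Global Anal. Geom. \textbf{24} (2003), 337--349.

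\bibitem{hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

\bibitem{kkms} M. Karpukhin, R. Kusner, P. McGrath, D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

\bibitem{kps} M. Karpukhin, R. Petrides, D. Stern, \emph{Existence of metrics maximizing the first Laplace eigenvalue on closed surfaces}, arXiv:2505.05293.

\bibitem{ks} M. Karpukhin, D. Stern, \emph{Min-max harmonic maps and a new characterization of conformal eigenvalues}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{ms} H. Matthiesen, A. Siffert, \emph{Existence of metrics maximizing the first eigenvalue on non-orientable surfaces}, J. Spectr. Theory \textbf{11} (2021); arXiv:1703.01264.

\bibitem{ms-asym} H. Matthiesen, A. Siffert, \emph{Sharp asymptotics of the first eigenvalue on some degenerating surfaces}, arXiv:1909.02974.

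\bibitem{ms-handle} H. Matthiesen, A. Siffert, \emph{Handle attachment and the normalized first eigenvalue}, arXiv:1909.03105.

\bibitem{nadirashvili} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. \textbf{6} (1996), 877--897.

\bibitem{nayatanishoda} S. Nayatani, T. Shoda, \emph{Metrics on a closed surface of genus two which maximize the first eigenvalue of the Laplacian}, C. R. Math. Acad. Sci. Paris \textbf{357} (2019), 84--98.

\bibitem{petrides14} R. Petrides, \emph{Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. \textbf{24} (2014), 1336--1376.

\bibitem{petrides23} R. Petrides, \emph{Extremal metrics for combinations of Laplace eigenvalues and minimal surfaces into ellipsoids}, J. Funct. Anal. \textbf{285} (2023).

\bibitem{petrides24} R. Petrides, \emph{Geometric spectral optimization on surfaces}, arXiv:2410.13347.

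\bibitem{rauchtaylor} J. Rauch, M. Taylor, \emph{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. \textbf{18} (1975), 27--59.

\bibitem{yangyau} P. C. Yang, S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980), 55--63.

\end{thebibliography}

\end{document}
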